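\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}

\def\F{\mathcal{F}}
\def\LL{\mathcal{L}}

\begin{document}

\title{Hypergraphs of uniformity at least five\\ do not jump above $r!/r^r$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A number $\alpha\in[0,1)$ is a \emph{jump} for $r$ if large $r$-graphs of density exceeding $\alpha$ by any fixed margin must contain large subgraphs of density at least $\alpha+c$, where $c>0$ does not depend on the margin.

Erd\H os proved that all numbers below $r!/r^r$ are jumps. Baber and Talbot found the first jumps beyond this range, for $r=3$. On the other hand it was recently shown that no such jumps exist when $r$ is large, and a proof for $r\geq18$ has been reported.

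We determine the set of jumps for every $r\geq5$: it is exactly $[0,r!/r^r)$. So the phenomenon discovered by Baber and Talbot can occur only for $r=3$ and possibly $r=4$. It follows that for $r\geq 5$ the Tur\'an densities of families of $r$-graphs are precisely $0$ and the numbers in $[r!/r^r,1]$.
\end{abstract}

\section{Introduction}
An \emph{$r$-graph} $G$ consists of a finite vertex set $V(G)$ and a family $E(G)$ of $r$-element subsets of $V(G)$, its \emph{edges}. If $G$ has $n$ vertices then its \emph{density} is $|E(G)|/\binom nr$.

A number $\alpha\in[0,1)$ is a \emph{jump} for $r$ if some $c>0$ has the following property. Given $\epsilon>0$ and $t\geq r$, every sufficiently large $r$-graph of density at least $\alpha+\epsilon$ has a $t$-vertex subgraph of density at least $\alpha+c$.

Erd\H os \cite{E} proved that $[0,r!/r^r)$ consists of jumps, and conjectured that $[0,1)$ does. Frankl and R\"odl \cite{FR} found non-jumps for each $r\geq3$. Baber and Talbot \cite{BT} then showed that jumps can occur in $[r!/r^r,1)$: for $r=3$ all numbers in $[0.2299,0.2316)$ and in $[0.2871,8/27)$ are jumps. This raises the question of which numbers in $[r!/r^r,1)$ are jumps for other values of $r$.

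Recent progress has been on the side of non-jumps. Liu and Mubayi \cite{LM} showed that $4/9$ is a non-jump for $r=3$, and Liu and Pikhurko \cite{LP} found an interval of non-jumps ending at $1$ for each $r\geq3$. Gu \cite{Gu} showed that the single value $r!/r^r$ is a non-jump for $r\geq5$, and Gillott and Shaw \cite{GS} used this to obtain long intervals of non-jumps for large $r$. The closest result to ours is due to Li, Liu and Mubayi, who proved that $[r!/r^r,1)$ contains no jumps when $r$ is sufficiently large. We quote it from Li and Liu \cite{LL}, who also report a machine-generated proof for $r\geq18$.

We settle the question for all $r\geq 5$.
\begin{theorem}\label{main:thm}
If $r\geq5$ then $\alpha\in[0,1)$ is a jump for $r$ if and only if $\alpha<r!/r^r$.
\end{theorem}
By the theorem of Baber and Talbot this statement is false for $r=3$. We have not been able to decide it for $r=4$, and we do not enlarge the known intervals of jumps for $r=3$.

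To describe the proof we need Lagrangians. A \emph{weighting} of $G$ is a vector $x$ of non-negative reals indexed by $V(G)$. Write $x(S)=\sum_{v\in S}x_v$ and
\[
p_G(x)=\sum_{e\in E(G)}\prod_{v\in e}x_v.
\]
The \emph{Lagrangian} $\lambda(G)$ is the maximum of $r!\,p_G(x)$ over weightings of total weight $1$. The \emph{Tur\'an density} $\pi(\F)$ of a family $\F$ is the limit, as $n\to\infty$, of the largest density of an $n$-vertex $r$-graph containing no member of $\F$.

\begin{theorem}[Frankl and R\"odl \cite{FR}]\label{FR:thm}
A number $\alpha$ is a jump for $r$ if and only if some finite family $\F$ of $r$-graphs satisfies $\pi(\F)\leq\alpha<\min_{F\in\F}\lambda(F)$.
\end{theorem}

Our task is to show that there is never room for such a family.
\begin{lemma}\label{main:lem}
If $r\geq5$ then the Lagrangians of $r$-graphs are dense in $[r!/r^r,1]$.
\end{lemma}

Suppose that $\alpha\geq r!/r^r$ is a jump, and let $\F$ be given by Theorem \ref{FR:thm}. By Lemma \ref{main:lem} there is an $r$-graph $G$ with $\alpha<\lambda(G)<\min_{F\in\F}\lambda(F)$. Subgraphs of blow-ups of $G$ have Lagrangian at most $\lambda(G)$, so these blow-ups contain no member of $\F$. Suitable blow-ups have density tending to $\lambda(G)$, so $\pi(\F)>\alpha$, a contradiction. Together with the result of Erd\H os this proves Theorem \ref{main:thm}.

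The next section proves Lemma \ref{main:lem}. As in the work of Li, Liu and Mubayi (see the description in \cite{LL}), we use auxiliary hypergraphs to control optimal weightings and further terms to produce overlapping intervals. The new ingredient is Lemma \ref{link:lem}, which lets us remove an arbitrary small fraction of one vertex link, with an exact formula for the effect.

\section{Constructing Lagrangians via links}
\subsection{The method}
It is convenient to rescale so that a single edge has value $1$. Let $\ell(G)=\lambda(G)r^r/r!$, the maximum of $p_G(x)$ over weightings of total weight $r$. Let $\LL_r$ be the closure of the set of values $\ell(G)$ of $r$-graphs, and put
\[
M_r=r^r/r!,\qquad \beta_r=\max\{b\geq1:[1,b]\subseteq\LL_r\}.
\]
Lemma \ref{main:lem} says that $\beta_r=M_r$ for $r\geq5$.

We work with $r$-graphs whose vertices are partitioned into $k$ labelled \emph{classes}. The \emph{profile} of an edge lists the number of its vertices in each class. The \emph{mass vector} $c(x)$ of a weighting lists the total weight of each class. We use the same letter for a class and its mass.

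Let $P$ be a continuous non-negative function of the masses, homogeneous of degree $r$, and let $\mathcal T$ be a set of profiles. Call $P$ \emph{admissible} (with profiles $\mathcal T$) if for every mass vector $c$ and every $\epsilon>0$ there is a partitioned $r$-graph $G$, with all profiles in $\mathcal T$, such that
\begin{itemize}
\item $p_G(x)\leq(1+\epsilon)P(c(x))$ for every weighting $x$;
\item $p_G(x)\geq(1-\epsilon)P(c)$ for some weighting $x$ with $c(x)=c$.
\end{itemize}
Write $\|P\|$ for the maximum of $P$ over mass vectors with sum $r$. Taking $c$ to be a maximiser shows that $\|P\|\in\LL_r$ whenever $P$ is admissible.

\begin{lemma}\label{sum:lem}
(i) Let $S_1,\ldots,S_m$ be the masses of disjoint unions of classes, let $t_1+\cdots+t_m=r$ with each $t_i\geq1$, and let $0<\nu_i\in\LL_{t_i}$. Then $\prod_i\nu_i(S_i/t_i)^{t_i}$ is admissible, using only profiles with $t_i$ vertices in the $i$th union.

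(ii) A sum of admissible functions with disjoint sets of profiles is admissible.
\end{lemma}
\begin{proof}
For (i), choose a $t_i$-graph $H_i$ with $\ell(H_i)$ close to $\nu_i$. Make each class in the $i$th union a copy of $V(H_i)$. The edges are the $r$-sets that meet the $i$th union, for every $i$, in $t_i$ vertices whose labels form an edge of $H_i$. The upper bound follows from the definition of $\ell(H_i)$. It is attained by weighting each class in proportion to an optimal weighting of $H_i$.

For (ii), take $G,G'$ with classes $V_i,V_i'$ and form new classes $V_i\times V_i'$. An $r$-set is an edge if it projects onto an edge of $G$ or onto an edge of $G'$. It cannot do both, since the profiles differ. So the new polynomial is the sum of $p_G$ and $p_{G'}$, evaluated at the two marginal weightings. Any two weightings with the same masses occur as marginals.
\end{proof}

We prove the following lemma in Section \ref{link:sec}.
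\begin{lemma}\label{link:lem}
Suppose that either $k=3$ and $16\delta\in\{0,1,\ldots,16\}$, or $k=4$ and $\delta\in(0,1/8]$ has a finite expansion in base $8$. Then there are $4$-graphs $H_1,\ldots,H_k$ on a common vertex set $X\cup Y$, every edge having two vertices in each of $X$ and $Y$, with the following properties. Every weighting with $x(X)=x(Y)=2$ satisfies
\[
p_{H_i}(x)\leq1\quad(1\leq i\leq k),\qquad \sum_{i=1}^kp_{H_i}(x)\leq k-\delta.
\]
For one such weighting $p_{H_1}(x)=1-\delta$ and $p_{H_2}(x)=\cdots=p_{H_k}(x)=1$.
\end{lemma}

Now add $k$ new vertices, with weights $e_1,\ldots,e_k$, and give them the links $H_1,\ldots,H_k$ in any order. The polynomial of the resulting $5$-graph is at most
\begin{equation}\label{cone:eq}
\bigl(e_1+\cdots+e_k-\delta\min_ie_i\bigr)(X/2)^2(Y/2)^2.
\end{equation}
Equality is attained at any given masses if the lightest new vertex receives $H_1$. So (\ref{cone:eq}) is admissible. When $k=4$ this holds, by approximation, for every real $\delta\in[0,1/8]$.

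We also need a variant. For $0\leq n\leq4$ let
\[
L_n(e_1,\ldots,e_4)=\max\Bigl\{\sum t_ie_i:0\leq t_i\leq1,\ \sum t_i=n\Bigr\}.
\]
Then
\begin{equation}\label{L:eq}
L_n(e_1,\ldots,e_4)(Z/4)^4
\end{equation}
is admissible if $n\in\{0,1\}$, if $n\in[2,4]$ is a multiple of $1/16$, or if $n\in[31/8,4]$. Indeed we may merge $X$ and $Y$ into one class $Z$, since the maximum of $(X/2)^2(Y/2)^2$ subject to $X+Y=Z$ is $(Z/4)^4$. For $n\geq31/8$ use $k=4$. For $2\leq n\leq3$ use $k=3$ with the three heaviest classes. For $3<n\leq4$ use $k=3$ with the three lightest, and add $e_i(Z/4)^4$ for the heaviest. The cases $n=0,1$ follow from Lemma \ref{sum:lem}(i).

Every admissible function that we use is a maximum of polynomials with non-negative coefficients. At a maximiser of $P$, with value $p=\|P\|$, fix one of these polynomials that agrees with $P$ there. The \emph{share} of one of its monomials is the value of that monomial divided by $p$. The Lagrange conditions state that
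\begin{equation}\label{share:eq}
\text{mass of a class}=\sum_{\text{monomials}}(\text{degree in that class})\times(\text{share}).
\end{equation}

For $r=5$ the function
\[
\phi(t)=(t/4)^4(5-t)
\]
will appear repeatedly. It is at most $1$ on $[0,5]$, increasing on $[0,4]$ and convex on $[0,3]$. Also $\phi(1.058)<0.0193$ and $\phi(2)=3/16$. With $q=t(5-t)/25$ we have
\begin{equation}\label{f:eq}
\phi(t)+\phi(5-t)=\tfrac{3125}{256}\,q(1-3q)<1.018,
\end{equation}
and this sum is less than $1$ for $3\leq t\leq3.5$.

\begin{lemma}\label{two:lem}
Let $r=5$ and $\|P\|\geq1$, and let $t$ be the mass of a union of classes at a maximiser. Suppose that the monomials of degree at least $2$ in this union all have degree $4$ in it, and have total value at most $\phi(t)$. Then $t<1.058$ or $t>3$.
\end{lemma}
\begin{proof}
By (\ref{share:eq}) we have $1+3\phi(t)-t\geq0$. The left side is convex on $[0,3]$, and is negative at $1.058$ and at $3$.
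\end{proof}

Below we use a few numerical bounds for explicit polynomials in one variable, of degree at most five. Each can be checked by differentiating.

\subsection{An example}
We first show how a known interval of values can extend itself. Placing a hypergraph inside part of another is the recursive device used by Pikhurko \cite{Pi} and by Liu and Pikhurko \cite{LP}.

Let $W$ be a union of classes, and let $P$ be admissible with no profile lying inside $W$. By Lemma \ref{sum:lem}, $P+V(W/r)^r$ is admissible for every $V\in[1,\beta_r]$. Its maximum depends continuously on $V$, so the definition of $\beta_r$ gives
\begin{equation}\label{sub:eq}
\|P+(W/r)^r\|\leq\beta_r\quad\Longrightarrow\quad\|P+\beta_r(W/r)^r\|\leq\beta_r.
\end{equation}

\begin{lemma}\label{top:lem}
If $\beta_5\geq1.41$ then $\beta_r=M_r$ for all $r\geq5$.
\end{lemma}
\begin{proof}
Take two classes $E,W$ and $P=\nu E(W/(r-1))^{r-1}$, where $1\leq\nu\in\LL_{r-1}$. Then $\|P\|=\nu$, so $\LL_{r-1}\subseteq\LL_r$; this is Peng's lifting \cite{Pe}. Put $q_r=((r-1)/r)^{r-1}$, so that $q_rM_r=M_{r-1}$.

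The conclusion of (\ref{sub:eq}) says that $P\leq\beta_r(1-(W/r)^r)$ when $E+W=r$. Letting $W\to r$ gives $\nu\leq q_r\beta_r$. Hence it is impossible to have both
\begin{equation}\label{both:eq}
\|P+(W/r)^r\|\leq\beta_r\quad\text{and}\quad\nu>q_r\beta_r.
\end{equation}

Let $r=5$ and suppose that $\beta_5<M_5$. For $\nu=1$ the maximum in (\ref{both:eq}) is $(1-256/3125)^{-4}<1.41$, so in general it is less than $\nu+0.41$. Take a complete $4$-graph with $\ell>q_5\beta_5$. As in \cite[Lemma 9]{GS}, repeatedly delete an edge of least weight under an optimal weighting, until one edge remains. Each deletion at most halves $\ell$.

Let $\nu$ be the last value of $\ell$ that exceeds $q_5\beta_5$. Either $\nu=1$, or $1\leq q_5\beta_5$ and $\nu\leq2q_5\beta_5$. As $q_5=0.4096$, both cases give $\nu+0.41\leq\beta_5$. So (\ref{both:eq}) holds, a contradiction.

For $r\geq6$ we use induction. We have $\beta_r\geq M_{r-1}>2$ and $q_r<1/2$. If $\beta_r<M_r$ then $\nu=\min\{\beta_r-1,M_{r-1}\}$ satisfies (\ref{both:eq}), since the maximum there is at most $\nu+1$.
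\end{proof}

We will also need some members of $\LL_3$. The $3$-graph $F_2=\{123,124,125,345\}$ has $\lambda(F_2)=(189+15\sqrt5)/961$ (see \cite{BT}), so
\[
\nu_1:=\ell(F_2)=1.04207\ldots.
\]
If $H$ consists of the cyclic triangles of a tournament then, by comparing coefficients,
\[
24\,p_H(x)=\Bigl(\sum x_v\Bigr)^3-\sum x_v^3-3\sum x_v\bigl(x(N^+(v))-x(N^-(v))\bigr)^2.
\]
So a regular tournament on $k$ vertices gives $\ell(H)=\frac98(1-k^{-2})$. The cases $k=5$ and $k=9$ give $27/25$ and $10/9$, and in the limit $9/8\in\LL_3$.

\subsection{Proof of Lemma \ref{main:lem}}
Throughout this subsection $r=5$ and $\beta=\beta_5$. By Lemma \ref{top:lem} it is enough to show that $\beta\geq1.41$. We use four families of admissible functions.

\begin{lemma}\label{A:lem}
The set $\LL_5$ contains $[1,1.034]$, $[1.073,1.092]$ and $[1.125,1.138]$.
\end{lemma}
\begin{proof}
The classes are $e_1,\ldots,e_4,X,Y$. Put $E=\sum e_i$, $W=X+Y$ and
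\[
R=\frac{EX^2Y^2}{16},\qquad T=e_1e_2e_3e_4X,\qquad U=\Bigl(\frac{e_1+e_2}3\Bigr)^3(e_3+e_4)Y.
\]
Give $k$ of the two classes $Z\in\{X,Y\}$ a term $E(Z/4)^4$, and give $l$ of the remaining ones a term $(Z/5)^5$. Let $S$ be the sum of these $k+l$ terms, and let $I$ be the sum of the last $l$. For $\delta\in[0,1/8]$ and $\eta\in\{0,1\}$ the function
\[
P_{\delta,\eta}=R-\delta\min_ie_i\cdot\frac{X^2Y^2}{16}+S+T+\eta U
\]
is admissible, by (\ref{cone:eq}) and Lemma \ref{sum:lem}.

Write $X=W(1+u)/2$ and $Y=W(1-u)/2$. Then $R+S-I=\phi(W)g_k(u)$, where
\[
g_0=(1-u^2)^2,\qquad g_1=g_0+\frac{(1\pm u)^4}{16},\qquad g_2=\frac98-\frac54u^2+\frac98u^4.
\]
Put $G_0=1$, $G_1=1.073$ and $G_2=9/8$. We have $g_k\leq G_k$ on $[-1,1]$, and $g_k\leq G_k-0.02$ when $|u|\geq0.22$.

Consider a maximiser of $P_{\delta,\eta}$ or of $R+S$, with value greater than $1$. If a term $(Z/5)^5$ has share $\sigma$ then $\sigma<1$, and (\ref{share:eq}) gives $Z\leq2+3\sigma$. Thus $\sigma\leq(Z/5)^5\leq((2+3\sigma)/5)^5$. By convexity $\sigma<0.0112$, and then $(Z/5)^5<0.0112$. So $I\leq0.0112\,l$. With $a=G_k+0.0112\,l$ it follows that $\|R+S\|\leq a$.

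We claim that
\begin{equation}\label{claim:eq}
\|P_{1/8,\eta}\|\leq\max\{a,\|R+S+\eta U\|\}.
\end{equation}
Take a maximiser, with value $p>1$. Since $T+U\leq\phi(E)$, Lemma \ref{two:lem} gives $E<1.058$ or $E>3$.

Suppose that $E<1.058$. If $|u|\geq0.22$ then $p\leq G_k-0.02+I+\phi(E)\leq a$. Otherwise
\[
XY^2\geq1.971^3\cdot1.22\cdot0.78^2>\tfrac{128}{27}E^3.
\]
Hence $T\leq\min_ie_i\cdot(E/3)^3X\leq\min_ie_i\cdot X^2Y^2/128$, and $p\leq\|R+S+\eta U\|$.

Suppose that $E>3$. If $k\geq1$ then (\ref{f:eq}) gives $p\leq1.018+\phi(2)/8+I\leq a$. If $k=0$ and $E\leq3.5$ it gives $p\leq1+I\leq a$. Finally let $k=0$ and $E>3.5$, and put $m=\min\{X,Y\}$. As $W<3E/7$,
\[
R\leq mEW^3/108\leq\tfrac15m(E/4)^4.
\]
The coefficient of $X$ in $T$ and that of $Y$ in $U$ are each at most $(E/4)^4$. With $t=(e_1+e_2)/E$, their sum is at most
\[
(E/4)^4\bigl(16t^2(1-t)^2+\tfrac{256}{27}t^3(1-t)\bigr)\leq\tfrac95(E/4)^4.
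\]
So $T+U\leq(E/4)^4(W-m/5)$, and $p\leq\phi(E)+I\leq a$. This proves (\ref{claim:eq}).

Now let $\delta$ vary. First take $\eta=0$, with the roles of $X$ and $Y$ in $S$ exchanged. This shows that $\LL_5$ contains every number from $a$ up to $\|R+S+e_1e_2e_3e_4Y\|$, which is at least $\|R+S+U\|$. Taking $\eta=1$ then shows that it contains every number from $a$ up to $\|R+S+T+U\|$.

For a lower bound on this last maximum set $e_1=e_2=0.31$ and $e_3=e_4=0.19$. If $k\neq1$ take $X=Y=2$. If $k=1$ give the term $E(Z/4)^4$ to $Y$ and take $X=1.84$, $Y=2.16$. The resulting intervals are as follows.
\begin{center}
\begin{tabular}{c|cccccc}
$(k,l)$&$(0,0)$&$(0,1)$&$(0,2)$&$(1,0)$&$(1,1)$&$(2,0)$\\ \hline
from&$1$&$1.0112$&$1.0224$&$1.073$&$1.0842$&$1.125$\\
to&$1.013$&$1.023$&$1.034$&$1.085$&$1.092$&$1.138$
\end{tabular}
\end{center}
Their union is the set in the statement.
\end{proof}

\begin{lemma}\label{B:lem}
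We have $\beta\geq1.092$.
\end{lemma}
\begin{proof}
By Lemma \ref{A:lem} it suffices to rule out $1.034\leq\beta<1.078$. Take five classes $c_1,\ldots,c_5$ and
\[
P=c_1c_2c_3c_4c_5+\sum_{i=1}^5(c_i/4)^4L_{n_i}(c_j:j\neq i).
\]
Let $n_1\in[31/8,4]$, let $n_2\in[2,4]$ be a multiple of $1/16$, and let $n_3,n_4,n_5\in\{0,\ldots,4\}$. By (\ref{L:eq}), $P$ is admissible.

Consider a maximiser with value $p>1.03$. Lemma \ref{two:lem} applies to each class. Suppose that $c_i>3$, and let $s=5-c_i$. Write $\Pi$ for the product of the other four masses and $\Sigma$ for the sum of their fourth powers. Expanding $s^4$ and applying AM--GM gives $s^4\geq\Sigma+252\Pi$, so $\Sigma+256\Pi\leq\frac{65}{64}s^4$. Hence
\[
p\leq\phi(c_i)+\tfrac5{256}(\Sigma+256\Pi)\leq\phi(5-s)+5.1(s/4)^4<1.03,
\]
as $s\leq2$. This is a contradiction.

So every $c_i<1.058$, and then (\ref{share:eq}) gives $c_i\geq1-4\phi(1.058)>0.922$. Since $(1.058/0.922)^5<2$, we conclude that
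\begin{equation}\label{ratio:eq}
\text{any two of the numbers $(c_i/4)^4c_j$ differ by a factor less than $2$.}
\end{equation}

Fix $n_1=4$. Increase $(n_3,n_4,n_5)$ from $(0,0,0)$ to $(4,4,4)$ one unit at a time, and for each triple let $n_2$ run from $2$ to $4$ in steps of $1/16$. The first function in this list has maximum at most $1+6\cdot1.058^5/256<1.034$. The last has maximum at least $1+20/256>1.078$. Let $P$ be the first with $\|P\|>\beta$, and let $P^-$ be its predecessor.

Suppose that $P$ has $n_2=2$. In passing to $P^-$ we add two terms $(c_i/4)^4c_j$ and remove one. By (\ref{ratio:eq}), $P^-\geq P$ at a maximiser of $P$, which is impossible.

So $P^-$ is obtained by lowering $n_2$ by $1/16$. Let $P'$ be obtained from $P$ by lowering $n_1$ to $31/8$. If $\|P'\|>\beta$ then (\ref{ratio:eq}) gives $P^-\geq P'$ at a maximiser of $P'$, which is again impossible. Thus $\|P'\|\leq\beta<\|P\|$. Varying $n_1$ continuously now contradicts the definition of $\beta$.
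\end{proof}

In the last two lemmas we write
\[
\omega=(W/5)^5,\qquad y=(5-W)/2,\qquad m=(W/3)^3y^2.
\]
Note that $m\leq1$ for $0\leq W\leq5$.

\begin{lemma}\label{C:lem}
We have $\beta\geq1.247$.
\end{lemma}
\begin{proof}
Let $H$ be a $3$-graph with $\ell(H)=\nu\leq10/9$. Take classes $E$, $F$ and one class $w_v$ for each vertex $v$ of $H$, and put $W=\sum w_v$. A \emph{small term} is a monomial $(E/4)^4c$ or $(F/4)^4c$, where $c$ is one of the other classes. For a set $N$ of small terms let $P_N$ be $EF\,p_H(w)$ plus the terms in $N$. This function is admissible. Put
\[
a(\nu)=\max_{0\leq W\leq5}(\nu m+\omega),\qquad
b(\nu)=\frac{\nu\cdot1.05^3\cdot0.925^2+2\phi(0.925)}{1-0.63^5}.
\]
We claim that $a(\nu)\leq\beta$ implies $b(\nu)\leq\beta$.

Suppose not. Evaluating at $W=3.15$ and $E=F=0.925$ shows that $\|P_N+\beta\omega\|>\beta$ when $N$ contains all small terms. Let $N$ be minimal with this property. By (\ref{sub:eq}) we have $p:=\|P_N+\omega\|>\beta$. Since $\|P_\emptyset+\omega\|=a(\nu)$, the set $N$ is not empty.

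We show that at a maximiser of $P_N+\omega$ every small term is at most $(\beta-1)\omega$. Deleting a member of $N$ and replacing $\omega$ by $\beta\omega$ then leaves a value of at least $p$, contradicting minimality.

Lemma \ref{two:lem} applies to $E$ and to $F$. If $E>3$ then $F<1.058$ and $W<2$, so
\[
p\leq\phi(E)+\tfrac{10}9\phi(5-E)+\phi(1.058)+0.4^5<1.07
\]
by (\ref{f:eq}). This contradicts Lemma \ref{B:lem}, and the same applies to $F$. So $E,F<1.058$ and $W>2.884$. Every small term is less than $0.0193$, so we are done if $\omega\geq1/4$.

Let $\omega<1/4$, and let $\mu,\tau,\sigma$ be the shares of $EF\,p_H(w)$, of the small terms and of $\omega$. The small terms total less than $0.04$, so $EF\,p_H(w)>0.8$ and $\tau\leq\mu/20$. By (\ref{share:eq}),
\[
W\geq3\mu+5\sigma\quad\text{and}\quad w_v\leq\mu+\tau+5\sigma w_v/W.
\]
Hence $w_v\leq0.35W$. Also $E,F\leq0.37W$. So every small term is at most
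\[
(1.058/4)^4\cdot0.37W<0.0019W<0.09\,\omega\leq(\beta-1)\omega.
\]
This proves the claim.

We use the following values. In each case the maximum defining $a(\nu)$ is attained with $3.1<W<3.3$.
\begin{center}
\begin{tabular}{c|cccc}
$\nu$&$1$&$\nu_1$&$27/25$&$10/9$\\ \hline
$a(\nu)<$&$1.091$&$1.133$&$1.170$&$1.201$\\
$b(\nu)>$&$1.125$&$1.171$&$1.213$&$1.247$
\end{tabular}
\end{center}
The first column gives $\beta\geq1.125$, so $\beta\geq1.138$ by Lemma \ref{A:lem}. The other three columns can now be applied in turn.
\end{proof}

\begin{lemma}\label{D:lem}
We have $\beta\geq1.42$.
\end{lemma}
\begin{proof}
Take three classes $E,F,W$. For $\nu,\kappa\in\LL_3\cap[1,9/8]$ the function
\[
P=\nu EF(W/3)^3+\kappa\bigl((E/3)^3+(F/3)^3\bigr)(W/2)^2
\]
is admissible. Put $s=\nu+\kappa/6$.

For fixed $W$ and $E+F$, the function $P$ is linear in $EF$. So in computing $\|P+\omega\|$ we may assume that $EF=0$ or $E=F$. In the first case the maximum is less than $1.14$. In the second case
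\[
P+\omega=\nu m+\kappa y^3W^2/54+\omega\leq s+0.0784.
\]
Since $m\leq1$, this inequality needs checking only for $\nu=1$ and $\kappa\in\{1,9/8\}$. The two maxima, both attained with $2.9<W<3$, are less than $1.2445$ and $1.2658$.

At $E=F=1$ and $W=3$ we have $P=s$ and $1-\omega=0.92224$. So (\ref{sub:eq}) shows that
\[
\beta\geq s+0.0784\quad\Longrightarrow\quad\beta\geq s/0.92224.
\]
Starting from Lemma \ref{C:lem}, we apply this to each row of the following table in turn.
\begin{center}
\begin{tabular}{cc|cc}
$\nu$&$\kappa$&$s+0.0784\leq$&$s/0.92224\geq$\\ \hline
$1$&$1$&$1.2451$&$1.2650$\\
$1$&$27/25$&$1.2584$&$1.2794$\\
$1$&$9/8$&$1.2659$&$1.2876$\\
$\nu_1$&$1$&$1.2872$&$1.3106$\\
$\nu_1$&$9/8$&$1.3080$&$1.3332$\\
$27/25$&$1$&$1.3251$&$1.3517$\\
$27/25$&$9/8$&$1.3459$&$1.3743$\\
$9/8$&$1$&$1.3701$&$1.4005$\\
$9/8$&$9/8$&$1.3909$&$1.4231$
\end{tabular}
\end{center}
The last row gives the result.
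\end{proof}

Lemma \ref{main:lem} follows from Lemmas \ref{D:lem} and \ref{top:lem}.

\subsection{Other results}
The set of Tur\'an densities of arbitrary, possibly infinite, families of $r$-graphs is the closure of the set of Lagrangians of $r$-graphs (Brown and Simonovits \cite{BS}, Pikhurko \cite{Pi}). An $r$-graph with an edge has Lagrangian at least $r!/r^r$. So Lemma \ref{main:lem} determines this set.
\begin{corollary}
For $r\geq5$ the set of Tur\'an densities of families of $r$-graphs is $\{0\}\cup[r!/r^r,1]$.
\end{corollary}

Baber and Talbot obtained their jumps from finite families whose Tur\'an density is positive but smaller than the Lagrangian of every member. By Theorems \ref{main:thm} and \ref{FR:thm}, such families do not exist for $r\geq5$.
\begin{corollary}
If $r\geq5$ and $\F$ is a finite non-empty family of $r$-graphs with $\pi(\F)>0$, then $\pi(\F)\geq\min_{F\in\F}\lambda(F)$.
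\end{corollary}

\subsection{Constructing the links}\label{link:sec}
We now prove Lemma \ref{link:lem}. The $4$-graph $H_1$ will be a $4$-partite $4$-graph of density $\theta=1-\delta$ between its parts. A non-uniform weighting can increase $p_{H_1}$, and we show that the other links then lose at least as much.

Let $A,B,C,D$ be disjoint copies of $\mathbb F_2^n$, where $n\geq2$. Put $X=A\cup D$ and $Y=B\cup C$. Fix a weighting with
\[
x(A)=1+u,\quad x(D)=1-u,\quad x(B)=1+v,\quad x(C)=1-v.
\]
For a character $\chi$ of $\mathbb F_2^n$ write $\hat A(\chi)=\sum_{a\in A}x_a\chi(a)$, and similarly for the other parts. The \emph{level} of a non-trivial character is the last coordinate on which it depends, so there are $2^{j-1}$ characters of level $j$. A \emph{cell} of level $j$ is the subset of a part obtained by prescribing the first $j$ coordinates.

Suppose that each pair $(s,t)\in(\mathbb F_2^n)^2$ is assigned a non-trivial character $\chi_{st}$. Define a $4$-graph $H$ as follows. A pair $(s,t)\in B\times C$ forms an edge with any two vertices of $A$, or any two vertices of $D$, on which $\chi_{st}$ takes different values. The same holds with $(B,C)$ and $(A,D)$ exchanged. Since
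\[
\tfrac14x(B)x(C)\bigl(x(A)^2+x(D)^2\bigr)+\tfrac14x(A)x(D)\bigl(x(B)^2+x(C)^2\bigr)=1-u^2v^2,
\]
we find that $p_H(x)$ equals $1-u^2v^2$ minus the \emph{penalty}
\[
\frac14\sum_{(s,t)\in B\times C}x_sx_t\bigl(\hat A(\chi_{st})^2+\hat D(\chi_{st})^2\bigr)
+\frac14\sum_{(s,t)\in A\times D}x_sx_t\bigl(\hat B(\chi_{st})^2+\hat C(\chi_{st})^2\bigr).
\]
So $p_H\leq1$, with equality at the uniform weighting. We use three assignments.
\begin{itemize}
\item In $H_2$ every pair gets the character $\chi_1$ of level $1$.
\item In $H_3$ the pair $(s,t)$ gets one of the two characters of level $2$, according to the value of $s_1+t_1$.
\item For $H_4$, let $3\leq j\leq n$ and consider the pairs $(s,t)$ that first differ in coordinate $j-2$. They form $2^j$ products of two cells of level $j-1$. Match these products by changing coordinate $j-1$ in both cells, and give the $2^{j-1}$ couples the $2^{j-1}$ characters of level $j$. All remaining pairs get $\chi_1$.
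\end{itemize}
Let $\pi_1$ and $\pi_2$ be the penalties of $H_2$ and $H_3$. For $j\geq3$ let $\pi_j$ be the part of the penalty of $H_4$ that comes from characters of level $j$.

We will take $H_1\subseteq A\times B\times C\times D$, containing a proportion $\theta$ of all quadruples. Then $p_{H_1}\leq1$, and $p_{H_1}=\theta$ at the uniform weighting. Only the bound on $\sum_ip_{H_i}$ remains to be proved.

\medskip\noindent\textbf{The case $k=3$.}
Let $n=2$. We use an elementary inequality. Suppose that $s_0,s_1,t_0,t_1\geq0$, with $s_0+s_1\leq1$ and $t_0+t_1\leq1$. Put $\sigma=|s_0-s_1|$ and $\tau=|t_0-t_1|$. For $0\leq h\leq4$, the sum of the first $h$ of $s_0t_0,s_1t_1,s_0t_1,s_1t_0$ is at most
\begin{equation}\label{elem:eq}
\tfrac h4(s_0+s_1)(t_0+t_1)+\tfrac14(\sigma+\tau+\sigma\tau).
\end{equation}

Split the sixteen pairs $(w,z)\in(\mathbb F_2^2)^2$ into four blocks according to $(w_1,z_1)$, taken in the order $00,11,01,10$. Order each block in the same way according to $(w_2,z_2)$. Let $\Omega$ consist of the first $16\theta$ pairs, and let $H_1$ consist of the quadruples $(a,b,c,d)$ with $(a+d,b+c)\in\Omega$.

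We may assume that $\Pi=x(A)x(B)x(C)x(D)$ is positive. Choose $a,b,c,d$ independently, with probabilities proportional to their weights, and put $w=a+d$ and $z=b+c$. Define
\begin{gather*}
\rho=|\mathbf E(-1)^{w_1}|,\qquad\rho'=|\mathbf E(-1)^{z_1}|,\\
\eta_i=\mathbf E\bigl[(-1)^{w_2}\mathbf 1_{w_1=i}\bigr],\qquad \eta_i'=\mathbf E\bigl[(-1)^{z_2}\mathbf 1_{z_1=i}\bigr].
\end{gather*}
Let $\eta=\max_i|\eta_i|$ and $\eta'=\max_i|\eta_i'|$. Apply (\ref{elem:eq}) inside the incomplete block, and then to the blocks themselves. This gives
\[
p_{H_1}(x)/\Pi=\mathbf P[(w,z)\in\Omega]\leq\theta+\tfrac14(\rho+\rho'+\rho\rho')+\tfrac12(\eta+\eta').
\]

On the other hand $\hat A(\chi)^2+\hat D(\chi)^2\geq2x(A)x(D)|\mathbf E\chi(w)|$, and similarly for $B$, $C$ and $z$. So $\pi_1\geq\Pi(\rho+\rho')/2$.

For the two characters of level $2$, the values of $|\mathbf E\chi(w)|$ are $\eta\pm\min_i|\eta_i|$. They are used with probabilities $(1\pm\rho')/2$, in some order. Since $\min_i|\eta_i|\leq(1-\rho)/2$, their average is at least $\eta-\rho'(1-\rho)/2$. Adding the symmetric bound, we obtain
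\[
(\pi_1+\pi_2)/\Pi\geq\tfrac14(\rho+\rho'+2\rho\rho')+\tfrac12(\eta+\eta').
\]
Hence $p_{H_1}(x)-\pi_1-\pi_2\leq\theta\Pi\leq\theta$, as required.

\medskip\noindent\textbf{The case $k=4$.}
Write $\theta=\sum_{j=1}^n\theta_j8^{-j}$ with digits $\theta_j\in\{0,\ldots,7\}$ and $n\geq2$. Then $\theta_1=7$.

A \emph{box} of level $j$ is a product of four cells of level $j$, one from each part. An \emph{orbit} of level $j$ is the union of the $2^j$ images of a box under simultaneous translation of the four parts. It contains a proportion $8^{-j}$ of all quadruples, and each cell of level $j$ is used by exactly one of its boxes.

Record coordinate $j+1$ of the four vertices by a sign vector $y\in\{\pm1\}^4$. An orbit of level $j$ splits into eight orbits of level $j+1$, one for each pair $\pm y$. List first the four with $y_1y_2y_3y_4=1$, and then the other four.

Let $O_0=A\times B\times C\times D$ and $Z_0^-=\emptyset$. Obtain $Z_j^-$ by adding to $Z_{j-1}^-$ the first $\theta_j$ of the eight orbits in $O_{j-1}$. Let $O_j$ be the next orbit, and put $Z_j^+=Z_j^-\cup O_j$. We take $H_1=Z_n^-$, so that $Z_j^-\subseteq H_1\subseteq Z_j^+$ for all $j$.

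For a set $Z$ of quadruples let $|Z|$ be its proportion. Define
\[
\Delta_j^\pm=|Z_j^\pm|-p_{Z_j^\pm}(x)+3u^2v^2+\pi_1+\cdots+\pi_j.
\]
Suppose, for a contradiction, that $\sum_ip_{H_i}(x)>3+\theta$. Then
\begin{equation}\label{bad:eq}
\Delta_n^-<0,\qquad\Delta_j^+<8^{-j}\quad(1\leq j\leq n).
\end{equation}

Put $s=u^2+v^2$ and $\epsilon_0=2s$. For $j\geq1$ let $\epsilon_j$ be the sum of $\hat A(\chi)^2+\hat B(\chi)^2+\hat C(\chi)^2+\hat D(\chi)^2$ over the characters of level $j$. We will prove that
\begin{equation}\label{inv:eq}
\Delta_j^\pm\geq\tfrac56\,4^{-j}(\epsilon_0+\cdots+\epsilon_j)\qquad(2\leq j\leq n).
\end{equation}
The case $j=n$ contradicts (\ref{bad:eq}).

\smallskip\noindent\emph{Passing from level $j$ to level $j+1$.}
Let $1\leq j<n$ and $N=2^j$. For a cell $S$ of level $j$, with halves $S_0$ and $S_1$, put
\[
f(S)=Nx(S),\qquad g(S)=N\bigl(x(S_0)-x(S_1)\bigr).
\]
Then $|g|\leq f$. Summing over the cells of all four parts, Parseval's identity gives
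\[
Q:=\sum_S(f(S)-1)^2=N(\epsilon_0+\cdots+\epsilon_j),\qquad\sum_Sg(S)^2=N\epsilon_{j+1}.
\]

Each character of level $j+1$ is assigned to two products $S\times T$ and $S'\times T'$ of four distinct cells of level $j$. This happens once in $B\times C$ and once in $A\times D$. Let $K$ be the least of the corresponding values $f(S)f(T)+f(S')f(T')$. Then
\[
\pi_{j+1}\geq K\epsilon_{j+1}/(4N^2).
\]

Let $J$ be the largest value of $f(S)f(T)$ for cells $S,T$ in different parts. Consider a box whose cells have values $f_i,g_i$ for $1\leq i\leq4$. The two sub-boxes with signs $\pm y$ have total weight
\[
\frac1{8N^4}\Bigl(f_1f_2f_3f_4+\sum_{i<i'}y_iy_{i'}g_ig_{i'}\prod_{l\neq i,i'}f_l+y_1y_2y_3y_4\,g_1g_2g_3g_4\Bigr).
\]
Sum this over the first $h$ pairs $\pm y$ in our list. Let $s_{ii'}$ be the resulting sum of $y_iy_{i'}$, and $q$ the sum of $y_1y_2y_3y_4$. If $h\in\{0,4,8\}$ then all $s_{ii'}$ vanish and $|q|\leq4$. Otherwise $\sum_{i'\neq i}|s_{ii'}|\leq3$ for each $i$, and $|q|\leq3$. Also $|g_1g_2g_3g_4|\leq\frac14J\sum g_i^2$.

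So the terms involving $g$ contribute at most $\frac9{32}JN^{-4}\sum g_i^2$ for each box. Summing over the boxes of $O_j$, they contribute at most $\frac9{32}JN^{-3}\epsilon_{j+1}$. The terms not involving $g$ give a convex combination of $\Delta_j^-$ and $\Delta_j^+$. Therefore
\begin{equation}\label{step:eq}
\Delta_{j+1}^\pm\geq\min\{\Delta_j^-,\Delta_j^+\}+\Bigl(K-\frac{9J}{8N}\Bigr)\frac{\epsilon_{j+1}}{4N^2}.
\end{equation}
We will use (\ref{step:eq}) twice at each level. A rough bound on the weights shows that the bracket is non-negative. The stronger hypothesis $\Delta_{j+1}^+<8^{-j-1}$ then improves the bound on the weights, and shows that the bracket is at least $5/6$.

\smallskip\noindent\emph{Proof of (\ref{inv:eq}) for $j=2$.}
Since $Z_1^+=O_0$, we have $\Delta_1^+\geq s+\pi_1$ and $\pi_1\geq(1-s)\epsilon_1/4$. So (\ref{bad:eq}) gives $s<1/8$ and $\epsilon_1<1/2$. It follows that
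\begin{equation}\label{one:eq}
\Delta_1^+\geq\tfrac78s+\tfrac14\epsilon_1,\qquad\tfrac72s+\epsilon_1<\tfrac12.
\end{equation}

Let $z$ be the product of $f$ over the eight cells of level $1$. By AM--GM the orbit $O_1$ has weight at least $\sqrt z/8$. Now $z=z_Xz_Y$, where
\begin{align*}
1\geq z_X&=\bigl(x(A)^2-\hat A(\chi_1)^2\bigr)\bigl(x(D)^2-\hat D(\chi_1)^2\bigr)\\
&\geq1-2u^2-(1+\sqrt s)^2\bigl(\hat A(\chi_1)^2+\hat D(\chi_1)^2\bigr),
\end{align*}
and similarly for $z_Y$. Using $(1+\sqrt s)^2\leq\frac54+5s$ and (\ref{one:eq}), we get
\[
1-z\leq\tfrac92s+\tfrac54\epsilon_1<\tfrac34.
\]
On $[1/4,1]$ we have $\sqrt z\geq1-\frac23(1-z)$. Thus $\Delta_1^-\geq\Delta_1^+-\frac38s-\frac5{48}\epsilon_1$, and so
\begin{equation}\label{oneb:eq}
\Delta_1^\pm\geq\tfrac12s+\tfrac7{48}\epsilon_1.
\end{equation}

At level $1$ the values of $f$ on $A$ are $x(A)\pm\hat A(\chi_1)$, and similarly on the other parts. Hence
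\[
K\geq2-2s-\epsilon_1,\qquad J\leq\Bigl(1+\frac{\sqrt s+\sqrt{\epsilon_1}}{\sqrt2}\Bigr)^2.
\]
By (\ref{one:eq}) and Cauchy--Schwarz, $(\sqrt s+\sqrt{\epsilon_1})^2<9/14$. So $K>1.5$ and $9J/16<1.39$.

Now (\ref{step:eq}), (\ref{oneb:eq}) and (\ref{bad:eq}) give $\frac12s+\frac7{48}\epsilon_1<\frac1{64}$. Hence $(\sqrt s+\sqrt{\epsilon_1})^2<0.139$, and so $K>1.89$ and $9J/16<0.9$. The bracket in (\ref{step:eq}) therefore exceeds $5/6$. With (\ref{oneb:eq}) this proves (\ref{inv:eq}) for $j=2$.

\smallskip\noindent\emph{The inductive step.}
Suppose that (\ref{inv:eq}) holds for some $j$ with $2\leq j<n$, so $N\geq4$. Write $Q=Q_-+Q_+$, separating the cells with $f<1$ from the others. For real $a,b$ and $d=(1-a)^2+(1-b)^2$ we have
\[
ab\geq\tfrac12-\tfrac12d\quad\text{and}\quad ab\geq\tfrac45-2d.
\]
Applying these to the values $\min\{f,1\}$ gives $K\geq\max\{1-\frac12Q_-,\frac85-2Q_-\}$. Also
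\[
J\leq\bigl(1+\sqrt{Q_+/2}\bigr)^2\leq\tfrac75+\tfrac74Q_+,
\]
so $9J/(8N)\leq\frac25+\frac12Q_+$. Thus
\begin{equation}\label{br:eq}
K-\frac{9J}{8N}\geq\max\bigl\{\tfrac35-\tfrac12Q,\ \tfrac65-2Q\bigr\}.
\end{equation}

The inductive hypothesis says that $\Delta_j^\pm\geq\frac56QN^{-3}$. By (\ref{bad:eq}) we have $Q<6/5$, so the bracket in (\ref{step:eq}) is non-negative. Therefore $\frac56QN^{-3}\leq\Delta_{j+1}^+<(2N)^{-3}$, which gives $Q<3/20$. By (\ref{br:eq}) the bracket is at least $9/10$, and (\ref{step:eq}) yields (\ref{inv:eq}) for $j+1$. This completes the proof of Lemma \ref{link:lem}.

\section{Open problems}
The only uniformity for which it is now unknown whether $[r!/r^r,1)$ contains a jump is $r=4$. Does Theorem \ref{main:thm} extend to this case?

Our method would need an analogue of Lemma \ref{link:lem} for $3$-graphs, and the construction does not adapt directly. In a $4$-graph link the characters are assigned to pairs of vertices. At level $j$ there are about $4^j$ pairs of cells and only about $2^j$ characters, so the levels from the third onwards all fit into one link. In a $3$-graph link the characters would be assigned to single vertices, and each level would use up a fixed proportion of a link.

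For $r=3$ jumps and non-jumps both occur in $[2/9,1)$, and little is known about how they are arranged. In particular, Erd\H os's question of whether $2/9$ is a jump remains open.

\end{document}
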